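\documentclass[parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\F}{\mathbb F}
\newcommand{\fu}{\mathfrak u}\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}\newcommand{\fm}{\mathfrak m}

\title{Einstein moduli of Stiefel manifolds and the finiteness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of the space of invariant Einstein metrics on a compact homogeneous space. For the real, complex and quaternionic Stiefel manifolds $V_k(\F^n)$ with $n$ large, we show that the dimension of the moduli space grows at least linearly in $k$. Thus it is unbounded even when the transitive group and the isotropy group are both simple. For pairwise inequivalent isotropy summands, we prove the finiteness conjecture of B\"ohm, Wang and Ziller for three summands and for a class of fibrations with arbitrarily many summands. We also show that the conjecture does not follow from the form of the equations alone.
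\end{abstract}

\tableofcontents

\section{Introduction}
Let $G/K$ be a compact homogeneous space with finite fundamental group. B\"ohm, Wang and Ziller \cite{BWZ} proved that the space of invariant Einstein metrics of fixed volume has finitely many components, each of them compact. Whether it is finite up to isometry is Open Problem~1.1 in \cite{Ja}; see also \cite[Section~3.1]{La}. If the isotropy summands are pairwise inequivalent, finiteness is conjectured in \cite{BWZ}.

The conjecture is known for two summands \cite{WZ} and for some special families, such as the generalized Wallach spaces. Following work of Graev \cite{Gr}, Bettiol and Friedman \cite{BF} bounded the number of isolated solutions and proved finiteness when a certain discriminant does not vanish. Their results for three summands require such a condition or a special pattern of structure constants.

Stiefel manifolds are the classical examples with equivalent summands. Jensen \cite{Je} found Einstein metrics on them by scaling the fibres over the Grassmannian. Further examples, finitely many on each space, were constructed in \cite{ADN,ASS}.

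Cort\'es and Krusche \cite{CK} express the generalized Ricci tensor of a Lie group, in any signature, as a quadratic polynomial in the coefficients of the bracket in an orthonormal frame. We use the similar, classical description of ordinary Einstein metrics in two ways. Since the expression is quadratic, it does not detect certain changes of phase of the bracket. Since it is algebraic, its solutions can be studied over $\C$.

In Section~\ref{gen:sec} we compute the scalar curvature of all invariant metrics on the Stiefel manifold $V_k(\F^n)$ of orthonormal $k$-frames, and its limit as $n\to\infty$. Non-degenerate critical points of the limit give Einstein metrics, see Proposition~\ref{persist:prop}. In Section~\ref{fam:sec} we construct such a point from the graph $K_{4,4}$ and deform the resulting metric by changes of phase. The outcome is as follows.

\begin{thm}\label{main:thm}
Let $\F\in\{\R,\C,\HH\}$ and $d\ge1$. Let $k\ge 48d$, and $k\ge 96d$ if $\F=\R$. For all sufficiently large $n$, the Stiefel manifold $V_k(\F^n)$ carries a real-analytic $d$-parameter family of pairwise non-homothetic Einstein metrics invariant under $\mathrm{SO}(n)$, $\mathrm{SU}(n)$ or $\mathrm{Sp}(n)$, respectively.
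\end{thm}

So finiteness fails for quotients of simple groups by simple subgroups, in all three classical series, and on manifolds of arbitrarily high connectivity. Moreover, there is no bound on the dimension of the moduli space.

In Section~\ref{ineq:sec} we turn to $\ell$ pairwise inequivalent summands. The equation $\Ric=g$ is then a system (\ref{system:eq}) of Laurent polynomials. It depends on the dimensions $d_i$, the Killing constants $b_i$ and the structure constants $L_{ijk}$. We call these data \emph{two-step} if the indices can be split into two sets $I,J$ such that every non-zero structure constant is, up to order, of the form $L_{iii}$, $L_{jjj}$ or $L_{ijj}$ with $i\in I$ and $j\in J$.

\begin{thm}\label{fin:thm}
If $\ell\le3$, or if the data are two-step, then the system (\ref{system:eq}) has only finitely many solutions in $(\C^*)^\ell$. In particular, the finiteness conjecture holds for these spaces.
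\end{thm}

No genericity is assumed. By \cite[Theorem~A]{BF} there are at most $13$ isolated solutions for $\ell=3$, so this now bounds the number of all solutions.

The data of a homogeneous space satisfy $d_ib_i\ge\sum_{j,k}L_{ijk}$ \cite{WZ}. Our last result shows that a proof of the full conjecture needs more than this inequality.

\begin{thm}\label{formal:thm}
For $\ell=11$ there are positive integers $d_i$, rational numbers $b_i$ and non-negative integers $L_{ijk}$, symmetric in $i,j,k$, such that $d_ib_i>\sum_{j,k}L_{ijk}$ for all $i$ and (\ref{system:eq}) has a circle of positive solutions.
\end{thm}

We do not claim that these data come from a homogeneous space. We do not settle the conjecture of \cite{BWZ} in general, nor the finiteness question for left-invariant metrics on compact Lie groups. The lower bound on $n$ in Theorem~\ref{main:thm} is not explicit.

Several of our tools have precedents. The two scales in Section~\ref{limit:sec} are those of Jensen's two metrics, and the limit functional resembles the one for metrics coupled to harmonic maps \cite{Mu}. The changes of phase are of the kind used for graded contractions \cite{MP}. Proving finiteness by expanding a hypothetical curve of solutions at infinity is a familiar strategy for central configurations \cite{HM}.

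The results are summarized in Section~\ref{table:sec}.

\section{Invariant Einstein metrics on Stiefel manifolds}\label{gen:sec}

\subsection{Preliminaries}
Let $G$ be compact, with Killing form $B$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a reductive decomposition. An invariant metric $g$ on $G/K$ with orthonormal basis $(e_a)$ of $\mathfrak p$ has scalar curvature
\begin{equation}\label{scal:eq}
\scal(g)=-\frac12\sum_aB(e_a,e_a)-\frac14\sum_{a,b}\big|[e_a,e_b]_{\mathfrak p}\big|_g^2,
\end{equation}
see \cite[7.39]{Be}. The gradient of $\scal$ on the space of invariant metrics is $-\Ric$, see \cite[Section~3.2]{La}. Hence $\Ric=g$ if and only if $g$ is a critical point of
\[ F=\scal+\log\det g.\]
We will also use symmetric criticality \cite{Pa}: if a compact group preserves a function, then the critical points of its restriction to the fixed point set are critical points of the function.

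\subsection{The scalar curvature}
Let $W$ be a $k$-dimensional Hermitian space over $\F$, with unitary group $U(W)$ and Lie algebra $\fu$. We regard $V_k(\F^n)$ as the space of isometric embeddings $W\to\F^n$, so that $U(W)$ acts on the right. Put
\[ N=n-k\ge3,\qquad \delta=\dim_\R\F,\qquad \nu=\frac{\delta N}2,\qquad \beta=\frac{\delta(n+2)}2-2 .\]
We write $\tr$ for the real part of the trace, $Q(X,Y)=\tr X^*Y$ and $|X|^2=Q(X,X)$.

We have $\mathfrak p=\fu\oplus\fm$. Here $\fm$ consists of the $N\times k$ matrices $Z$, embedded as $\left(\begin{smallmatrix}0&-Z^*\\Z&0\end{smallmatrix}\right)$, and $Q$ on $\fm$ is the form induced by this embedding. An invariant metric is a pair $(g,p)$. It consists of a scalar product $g$ on $\fu$ and a positive Hermitian operator $p$ on $W$, which defines the scalar product $Q(Zp^{-1},Z)$ on $\fm$. For $\F=\C$ the metrics invariant under $\mathrm{SU}(n)$ and $\mathrm U(n)$ are the same, and we compute with $\mathrm U(n)$.

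\begin{lem}\label{F:lem}
Let $(e_a)$ be a $g$-orthonormal basis and $(E_a)$ a $Q$-orthonormal basis of $\fu$. Then
\begin{align*}
F(g,p)={}&\scal_\fu(g)+\log\det g+2\nu(\beta\tr p-\log\det p)\\
&-\frac\nu2\sum_ag(E_a,pE_ap)-\frac\nu2\sum_a\big|p^{-1/2}[e_a,p]p^{-1/2}\big|^2,
\end{align*}
where $\scal_\fu(g)$ is the scalar curvature of the left-invariant metric $g$ on $U(W)$.
\end{lem}

\begin{proof}
If $(Y_b)$ is a $Q$-orthonormal basis of $\fm$, then $Z_b=Y_bp^{1/2}$ is orthonormal for the metric. For every endomorphism $A$ of $W$ we have $\sum_bQ(Y_bA,Y_b)=2\nu\tr A$. In particular, $\fm$ contributes $-2\nu\log\det p$ to the logarithm of the determinant.

We have $-\frac12B=\beta Q$ on $\fm$ and $-\frac12B=-\frac12B_\fu+\nu Q$ on $\fu$. Apart from $\scal_\fu(g)$, the Killing form therefore contributes $2\nu\beta\tr p+\nu\sum_a|e_a|^2$ to (\ref{scal:eq}).

Since $[X,Z]=-ZX$, the brackets $[\fu,\fm]$ contribute $-\nu\sum_a|p^{1/2}e_ap^{-1/2}|^2$. For $X\in\fu$ and $Y=p^{1/2}Xp^{-1/2}$ we have $\tr Y^2=-|X|^2$. Hence
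\[ 2\big(|Y|^2-|X|^2\big)=|Y+Y^*|^2=\big|p^{-1/2}[X,p]p^{-1/2}\big|^2,\]
which gives the last term.

Finally, $[\fm,\fm]_{\mathfrak p}\subset\fu$. For $X,X'\in\fu$,
\[ \sum_{b,c}Q([Z_b,Z_c],X)\,Q([Z_b,Z_c],X')=2\nu\,Q(pXp,X'),\]
which gives the remaining term.
\end{proof}

\subsection{The limit functional}\label{limit:sec}
Fix a semisimple subalgebra $\fl\subset\fu$, and let $\fq$ be its $Q$-orthogonal complement. Put $\varepsilon=\nu^{-1/2}$. Every invariant metric can be written uniquely as
\begin{equation}\label{chart:eq}
g(X+Y,X+Y)=b(X,X)+\varepsilon^{-2}a(Y-\varepsilon\Psi X,Y-\varepsilon\Psi X),\qquad p=\beta^{-1}(1+\varepsilon\Phi),
\end{equation}
for $X\in\fl$ and $Y\in\fq$. Here $b$ and $a$ are scalar products on $\fl$ and $\fq$, the map $\Psi:\fl\to\fq$ is linear, and $\Phi$ is Hermitian.

With a $b$-orthonormal basis $(X_\alpha)$ of $\fl$, define
\[ \Delta_b\Phi=-\sum_\alpha[X_\alpha,[X_\alpha,\Phi]],\qquad
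F^\fl(b,\Phi)=\scal_\fl(b)+\log\det b+|\Phi|^2-\frac12Q(\Delta_b\Phi,\Phi).\]
Let $S_\alpha$ be the $a$-symmetric part of $\ad X_\alpha|_\fq$, and let
\[ d\Psi(X,X')=[X,\Psi X']-[X',\Psi X]-\Psi[X,X'].\]

\begin{lem}\label{limit:lem}
Up to a constant depending only on $n$, the function $F$ equals a function $F_\varepsilon(b,a,\Psi,\Phi)$ which is real-analytic in all variables, including $\varepsilon$, near $\varepsilon=0$. Moreover,
\[ F_0=F^\fl(b,\Phi)+\log\det a-\frac12\tr_Qa-\sum_\alpha|S_\alpha|_a^2-\frac14\sum_{\alpha,\alpha'}|d\Psi(X_\alpha,X_{\alpha'})|_a^2 .\]
\end{lem}

\begin{proof}
Let $(Y_\mu)$ be an $a$-orthonormal basis of $\fq$. The vectors $e_\alpha=X_\alpha+\varepsilon\Psi X_\alpha$ and $f_\mu=\varepsilon Y_\mu$ form a $g$-orthonormal basis. For $Z\in\fu$ we have
\[ |Z|_g^2=|Z_\fl|_b^2+|\varepsilon^{-1}Z_\fq-\Psi Z_\fl|_a^2 .\]
The squared norms of the brackets are therefore polynomials in $\varepsilon$, with
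\begin{align*}
|[e_\alpha,e_{\alpha'}]|_g^2&=|[X_\alpha,X_{\alpha'}]|_b^2+|d\Psi(X_\alpha,X_{\alpha'})|_a^2+O(\varepsilon),\\
|[e_\alpha,f_\mu]|_g^2&=|[X_\alpha,Y_\mu]|_a^2+O(\varepsilon),\qquad |[f_\mu,f_{\mu'}]|_g^2=O(\varepsilon^2).
\end{align*}
For $D=\ad X_\alpha|_\fq$ we have $B_\fu(X_\alpha,X_\alpha)=B_\fl(X_\alpha,X_\alpha)+\tr D^2$ and $|D|_a^2+\tr D^2=2|S_\alpha|_a^2$. So $\scal_\fu(g)$ tends to $\scal_\fl(b)$ together with the last two terms of $F_0$. Also $\log\det g=\log\det b+\log\det a+\mathrm{const}$.

The difference $\beta_0=\beta-\nu$ does not depend on $n$. Up to a constant, the other three terms in Lemma~\ref{F:lem} are
\begin{gather*}
2\varepsilon^{-2}\big(\varepsilon\tr\Phi-\log\det(1+\varepsilon\Phi)\big),\\
-\frac{1}{2(1+\beta_0\varepsilon^2)^{2}}\sum_a\varepsilon^2g\big(E_a,(1+\varepsilon\Phi)E_a(1+\varepsilon\Phi)\big),\\
-\frac12\sum_a\big|(1+\varepsilon\Phi)^{-1/2}[e_a,\Phi](1+\varepsilon\Phi)^{-1/2}\big|^2 .
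\end{gather*}
They are analytic at $\varepsilon=0$, with values $|\Phi|^2$, $-\frac12\tr_Qa$ and $-\frac12\sum_\alpha|[X_\alpha,\Phi]|^2$.
\end{proof}

We identify the inverse of $g$ with a $Q$-symmetric operator $C$ on $\fu$.

\begin{prop}\label{persist:prop}
Let $\Gamma$ be a compact group of unitary transformations of $W$ normalizing $\fl$; for $\F=\C$ we also allow antiunitary ones. Suppose that $(b_0,\Phi_0)$ is a non-degenerate critical point of the restriction of $F^\fl$ to the $\Gamma$-invariant pairs. Then, for all large $n$, there is a $\Gamma$-invariant metric $(g_n,p_n)$ with $\Ric=g$. As $n\to\infty$, the associated operators satisfy
\[ C_n\to C_0:=b_0^{-1}\oplus0,\qquad \Phi_n\to\Phi_0 .\]
\end{prop}

\begin{proof}
Let $\mathcal B$ be the space of maps $\fl\to\fq$ of the form $X\mapsto[Y,X]$ with $Y\in\fq$. By Whitehead's lemma, $\mathcal B$ is the kernel of $d$. Consider the $\Gamma$-invariant slice $\mathcal S=\{\Psi\perp\mathcal B\}$, where orthogonality refers to $Q$.

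The last two terms of $F_0$ are non-positive. They vanish to second order along $a=2Q$ and $\Psi=0$, respectively. Thus $(b_0,2Q,0,\Phi_0)$ is a critical point of $F_0$ on $\mathcal S^\Gamma$. Its Hessian splits into three blocks, corresponding to $(b,\Phi)$, $a$ and $\Psi$. The first is non-degenerate by assumption, and the other two are negative definite.

The implicit function theorem gives critical points of $F_\varepsilon$ on $\mathcal S^\Gamma$ converging to this point. By symmetric criticality they are critical on $\mathcal S$. The stated limits follow from (\ref{chart:eq}).

It remains to check the directions transverse to $\mathcal S$. The map $\psi=\varepsilon\Psi$ is determined by $C$, because its graph is $C(\fl)$. It depends smoothly on $C$ near $C_0$. At $C_0$, the infinitesimal action of $Y\in\fq$ changes $\psi$ by $X\mapsto[Y,X]$. Hence, for $C$ near $C_0$, the $\mathcal B$-component of $\psi$ is submersive along the $U(W)$-orbit of $C$. So the orbit and the slice together span the tangent space at $(g_n,p_n)$. Since $F$ is $U(W)$-invariant, this point is critical for $F$.
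\end{proof}

\section{Continuous families of Einstein metrics}\label{fam:sec}

\subsection{A graph and a torus}
Let $V=\Z_8\times\{1,\dots,d\}$, where integers are added to the first component. For $v\in V$ and $s\in\{\pm1,\pm3\}$ let $[v,s]=\{v,v+s\}$, and let $E$ be the set of these edges. Each of the $d$ components of this graph is a complete bipartite graph $K_{4,4}$. Put
\[ r_v=[v,1]+[v,3]-[v,-1]-[v,-3]\in\Z^E,\qquad R=\mathrm{span}_\Z\{r_v\mid v\in V\}.\]
We write $\|\cdot\|$ for the $\ell^1$-norm on $\Z^E$.

\begin{lem}\label{cut:lem}
\begin{enumerate}
\item The only elements of $R$ of norm at most $4$ are $0$ and the $\pm r_v$.
\item If three such elements have sum zero, then one of them vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in\{1,3\}$, the coefficient of $[v,s]$ in $\sum_wf(w)r_w$ is $f(v)-f(v+s)$. So the norm of this element is the sum, over all $t\in\Z$, of the number of edges leaving $\{f>t\}$. A subset of one component with $i$ even and $j$ odd vertices is left by $i(4-j)+j(4-i)$ edges. For a non-empty proper subset this number is at least $4$, with equality only for a single vertex or its complement. This proves the first claim.

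The element vanishes only if $f$ is constant on each component. A sum of three terms $\pm r_v$ corresponds to a non-zero function $f$ supported on at most three vertices, so it does not vanish.
\end{proof}

Let $W_0$ be the complex Hermitian space with an orthonormal basis consisting of a vector $w_e$ for each edge $e$ and a vector $w_{v,s}$ for each half-edge $(v,s)$. Its dimension is $48d$. Let $W_0^\F$ be the underlying real space, $W_0$ itself, or $W_0\otimes_\C\HH$, according as $\F=\R$, $\C$ or $\HH$. We write
\[ W=W_0^\F\oplus\F^{k_0},\qquad k_0\ge0,\]
and regard complex matrices on $W_0$ as operators on $W$. Each basis vector generates a subspace of $W_0^\F$, which we call its \emph{line}. For $\F=\R$ this is a real plane.

The torus $\widetilde T=\mathrm U(1)^E$ acts with weight $e$ on $w_e$ and on the two half-edge vectors of $e$. It acts trivially on $\F^{k_0}$. Let $T\subset\widetilde T$ be the common kernel of the characters $r_v$. Two weights of $\widetilde T$ agree on $T$ exactly when their difference lies in $R$. By Lemma~\ref{cut:lem}, the weights $0$ and $\pm e$ remain distinct on $T$. Hence
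\begin{equation}\label{commute:eq}
\text{every operator on $W$ commuting with $T$ commutes with $\widetilde T$.}
\end{equation}

Let $\fl_v\cong\mathfrak{su}(2)$ act in the standard way, simultaneously, on the two ordered pairs
\[ (w_{v,1},w_{v,-1})\quad\text{and}\quad(w_{v,-3},w_{v,3}),\]
and trivially on the other basis vectors. Let $X_v,Y_v,Z_v\in\fl_v$ act on each pair by $-\frac i2$ times the Pauli matrices, so that $Z_v$ is diagonal and $[X_v,Y_v]=Z_v$. Put $\fl=\bigoplus_v\fl_v$. The relation $r_v$ says precisely that $T$ normalizes $\fl_v$.

Let $D_v\subset W$ be the sum of the four half-edge lines at $v$. Put $D=\bigoplus_v D_v$ and $S=D^\perp$.

Let $\Phi_0$ be the Hermitian operator which sends $w_{v,s}$ to $\kappa\,w_{[v,s]}$, sends $w_e$ to $\kappa$ times the sum of the two half-edge vectors of $e$, and vanishes on $\F^{k_0}$. We fix $\kappa>0$ by requiring $|\Phi_0|^2=|V|$.

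Finally, let $\Gamma$ be the compact group generated by
\begin{itemize}
\item $T$ and $U(\F^{k_0})$,
\item the permutations of the basis induced by the affine maps of $\Z_8$ and by the permutations of the components, and
\item complex conjugation, which for $\F=\HH$ is realized by the matrix $j\cdot\mathrm{Id}$.
\end{itemize}
Multiplication by $-1$ reverses both ordered pairs above. Multiplication by $3$ reverses and interchanges them. So $\Gamma$ normalizes $\fl$ and $T$, and it acts transitively on the half-edges.

\subsection{A critical point of the limit functional}

\begin{prop}\label{crit:prop}
Let $b_0$ be the scalar product on $\fl$ for which the $X_v,Y_v,Z_v$ are orthogonal and have squared length $\frac38$. Then $(b_0,\Phi_0)$ is a non-degenerate critical point of $F^\fl$ on the $\Gamma$-invariant pairs.
\end{prop}

\begin{proof}
The torus $T$ rotates $\mathrm{span}\{X_v,Y_v\}$ with weights $\pm([v,1]-[v,-1])$. By Lemma~\ref{cut:lem}, all these weights are non-zero and distinct on $T$. A $\Gamma$-invariant $b$ is therefore given by a number $c>0$ and a matrix $\gamma$, as follows. The vectors $\sqrt cX_v,\sqrt cY_v$ are orthonormal and orthogonal to all $Z_w$. The inverse of the Gram matrix of the $Z_v$ is $\gamma=h(1+\eta)$, where $h>0$ and $\eta$ is symmetric with zero diagonal. Formula (\ref{scal:eq}) gives
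\[ \scal_\fl(b)=\sum_v\Big(2c-\frac{c^2}2(\gamma^{-1})_{vv}\Big).\]

A Hermitian operator is the sum of a part interchanging $D$ and $S$ and a part $\Phi'$ preserving them. The operator $\Delta_b$ respects this splitting, and on the first part it is multiplication by $\frac c2+\frac h4$. For a $\Gamma$-invariant operator, (\ref{commute:eq}) shows that the first part only links half-edges with their own edges. Its coefficients are real, by invariance under conjugation, and equal, by transitivity. So $\Phi=\rho\Phi_0+\Phi'$ with $\rho\in\R$.

Expanding in $\eta$, we obtain, up to a constant,
\[ F^\fl=|V|\,f(c,h,\rho)+\Big(\frac12-\frac{c^2}{2h}\Big)\tr\eta^2+\frac12Q\big((2-\Delta_b)\Phi',\Phi'\big)+O(|\eta|^3),\]
where
\[ f=2c-\frac{c^2}{2h}-2\log c-\log h+\rho^2\Big(1-\frac c4-\frac h8\Big).\]
The pair $(b_0,\Phi_0)$ corresponds to $c=h=\frac83$, $\rho=1$, $\eta=0$, $\Phi'=0$. At this point
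\[ f_c=2-1-\tfrac34-\tfrac14=0,\qquad f_h=\tfrac12-\tfrac38-\tfrac18=0,\qquad f_\rho=0,\]
and
\[ \mathrm{Hess}\,f=\begin{pmatrix}-\frac3{32}&\frac38&-\frac12\\[2pt] \frac38&-\frac{15}{64}&-\frac14\\[2pt] -\frac12&-\frac14&0\end{pmatrix},\qquad \det\mathrm{Hess}\,f=\frac{81}{512}.\]
The coefficient of $\tr\eta^2$ is $-\frac56$.

Finally, $\Delta_{b_0}$ is $\frac83$ times the sum of the Casimir operators of the $\fl_v$. The operators preserving $D$ and $S$ decompose into trivial representations, spin one representations of a single $\fl_v$, and products of spin one-half representations of two different $\fl_v$. The corresponding eigenvalues are $0$, $\frac{16}3$ and $4$. None of them is $2$.
\end{proof}

From now on, $(g_n,p_n)$ denotes the Einstein metric given by Propositions~\ref{persist:prop} and~\ref{crit:prop}.

\subsection{Changes of phase}
Decompose $\fu^\C=\bigoplus_m\fu_m$ into weight spaces of $\widetilde T$. All weights satisfy $\|m\|\le2$.

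For $\varphi\in\R^d$, put $\varphi_v=\varphi_j$ if $v=(0,j)$, and $\varphi_v=0$ for all other vertices. If the support of $m$ consists of two edges meeting at $v$, let $\Theta(m)$ be $\varphi_v$ times the coefficient of $[v,1]$ in $m$. Otherwise let $\Theta(m)=0$. The function $\Theta$ is odd. Therefore
\[ U_\varphi|_{\fu_m}=e^{i\Theta(m)}\]
defines a $Q$-orthogonal transformation of $\fu$. It is not in general an automorphism. Put $g^\varphi=g(U_\varphi^{-1}\cdot,U_\varphi^{-1}\cdot)$.

\begin{lem}\label{phase:lem}
Let $m_1,m_2,m_3$ have norm at most $2$ and sum zero. Then $\Theta(m_1)+\Theta(m_2)+\Theta(m_3)$ depends only on the classes of the $m_i$ modulo $R$.
\end{lem}

\begin{proof}
Let $(m_i')$ be a second such triple with the same classes. By Lemma~\ref{cut:lem}, the differences $m_i'-m_i$ either all vanish, or are $r_v$, $-r_v$ and $0$ in some order.

If $m_i'-m_i=\pm r_v$, then $m_i$ and $m_i'$ are each supported on exactly two edges at $v$. Hence $\Theta(m_i')-\Theta(m_i)=\pm\varphi_v$, and the two changes cancel.
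\end{proof}

\begin{prop}\label{twist:prop}
If $(g,p)$ is $T$-invariant, then $F(g^\varphi,p)=F(g,p)$. Consequently, all the metrics $(g_n^\varphi,p_n)$ satisfy $\Ric=g$.
\end{prop}

\begin{proof}
The weight spaces of $T$ are $\fu_\xi=\bigoplus_{m\in\xi}\fu_m$, where $\xi\in\Z^E/R$. By Lemma~\ref{phase:lem}, there are real numbers $\theta(\xi,\xi')$ such that
\[ [U_\varphi X,U_\varphi Y]=e^{i\theta(\xi,\xi')}\,U_\varphi[X,Y]\qquad\text{for all }X\in\fu_\xi,\ Y\in\fu_{\xi'}.\]

The sum $\sum|[e_a,e_b]|_g^2$ is the square of a Hilbert--Schmidt norm. It can be computed in any basis of $\fu^\C$ that is orthonormal for the Hermitian extension of $g$. Since $g$ is $T$-invariant, we can choose such a basis inside the spaces $\fu_\xi$. Its image under $U_\varphi$ is $g^\varphi$-orthonormal, and the phases $e^{i\theta}$ drop out. So the sum is the same for $g$ and $g^\varphi$.

The Killing form of $\fu$ is $\widetilde T$-invariant. By (\ref{commute:eq}), so are the operator $X\mapsto pXp$ and the quadratic form $X\mapsto|p^{-1/2}[X,p]p^{-1/2}|^2$. All three are therefore invariant under $U_\varphi$. Also $\det g^\varphi=\det g$. Lemma~\ref{F:lem} now gives the first claim.

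Thus $(g,p)\mapsto(g^\varphi,p)$ is a diffeomorphism of the space of $T$-invariant metrics which preserves $F$. It maps critical points to critical points, and symmetric criticality gives the second claim.
\end{proof}

\subsection{Isometry classes}
The metrics $(g_n^\varphi,p_n)$ are fixed by $T\times U(\F^{k_0})$. Let $\mathfrak s$ be the Lie algebra of this group. For $\tau\in\R^d$ put $A_\tau=\frac{d}{dt}\big|_{t=0}U_{t\tau}$.

\begin{lem}\label{transv:lem}
For all large $n$ and all $\varphi$ in a neighbourhood $\Omega$ of $0$, no non-zero derivative of $\varphi\mapsto(g_n^\varphi,p_n)$ in a direction $\tau\in\R^d$ vanishes, and no such derivative is tangent to the $U(W)$-orbit. That is, the derivative in direction $\tau$ lies in the tangent space of the orbit only for $\tau=0$.
\end{lem}

\begin{proof}
Consider the linear map
\[ \fu\oplus\R^d\ni(Y,\tau)\longmapsto\big([\ad Y+A_\tau,C],\,[Y,\Phi]\big).\]
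For $(C,\Phi)=(U_\varphi C_nU_\varphi^{-1},\Phi_n)$ its kernel contains $\mathfrak s\oplus0$, and we must prove equality. By semicontinuity of the rank, it suffices to do so for $(C_0,\Phi_0)$.

Let $H_\tau\in\fu$ multiply each $w_{v,1}$ by $i\tau_v$ and annihilate all other basis vectors and $\F^{k_0}$. The skew operators $A_\tau$ and $\ad H_\tau$ agree on $\fl$. Since $C_0$ is symmetric with image $\fl$, we have $[A_\tau,C_0]=[\ad H_\tau,C_0]$. So if $(Y,\tau)$ lies in the kernel, then $Y'=Y+H_\tau$ normalizes $\fl$ and $Y$ commutes with $\Phi_0$.

An element normalizing the semisimple algebra $\fl$ is the sum of an element of $\fl$ and an element centralizing $\fl$. Hence $Y'$ preserves each $D_v$, and so does $Y$. Then $Y$ preserves $\Phi_0(D_v)$, which is the sum of the lines of the four edges at $v$. Intersecting these spaces for adjacent vertices, we see that $Y$ preserves each edge line. As $\Phi_0$ is injective on $D_v$, the operator $Y$ also preserves each half-edge line. It acts there in the same way as on the corresponding edge line.

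The element $[Y',Z_v]\in\fl_v$ preserves all lines, so it is a multiple of $Z_v$. It is orthogonal to $Z_v$, hence zero. It follows that $Y$ acts on the lines of an edge $e$ and of its half-edges by a scalar $iy_e$, with $y_e\in\R$.

The condition that $Y'$ normalizes $\fl_v$ now reads
\[ \tau_v+y_{[v,1]}+y_{[v,3]}-y_{[v,-1]}-y_{[v,-3]}=0 .\]
Summing over the vertices of the $j$-th component gives $\tau_j=0$. The same equations then say that $Y\in\mathfrak s$.
\end{proof}

\begin{lem}\label{orbit:lem}
The invariant metrics on $V_k(\F^n)$ isometric to a given one form finitely many $U(W)$-orbits.
\end{lem}

\begin{proof}
Let $G$ be $\mathrm{SO}(n)$, $\mathrm{SU}(n)$ or $\mathrm{Sp}(n)$, and let $\widehat G$ be the isometry group of the given metric. An isometry from another invariant metric to the given one yields a homomorphism $G\to\widehat G$.

The real algebraic set of Lie algebra homomorphisms $\mathfrak g\to\widehat{\mathfrak g}$ has finitely many components. Since $\mathfrak g$ is semisimple, every conjugacy class is open in it \cite{NR}. So there are only finitely many conjugacy classes.

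Two metrics giving conjugate homomorphisms are related by a $G$-equivariant isometry. Every $G$-equivariant diffeomorphism of $V_k(\F^n)$ is right multiplication by an element of $U(W)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}]
By Lemmas~\ref{transv:lem} and~\ref{orbit:lem}, there is no non-constant smooth curve in $\Omega$ along which all the metrics $(g_n^\varphi,p_n)$ are isometric. Indeed, by connectedness they would lie in a single orbit.

Consider the orthogonally invariant polynomials in the curvature tensor and its covariant derivatives. They are real-analytic functions of $\varphi$. Choose finitely many of them and a point of $\Omega$ at which their differentials have the largest possible rank $r$.

Suppose $r<d$. Then there is a non-constant curve through this point along which all the invariants are constant. Invariants separate the orbits of a compact group. By compactness, the curvature tensors and all their derivatives at two points of the curve therefore correspond under a single linear isometry. Complete, simply connected, real-analytic Riemannian manifolds with this property are isometric \cite[Chapter~VI]{KN}. This is a contradiction.

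Hence $r=d$, and the invariants are injective on a small ball. The metrics parametrized by this ball are pairwise non-isometric. They all satisfy $\Ric=g$ by Proposition~\ref{twist:prop}, so they are pairwise non-homothetic.
\end{proof}

\section{Results for inequivalent summands}\label{ineq:sec}

\subsection{Preliminaries}
Suppose that $\mathfrak p=\fm_1\oplus\dots\oplus\fm_\ell$ with pairwise inequivalent irreducible summands. Fix a bi-invariant metric $Q$. Put $d_i=\dim\fm_i$ and $B|_{\fm_i}=-b_iQ|_{\fm_i}$. Let $L_{ijk}$ be the sum of the squares of the structure constants of type $(\fm_i,\fm_j,\fm_k)$ in a $Q$-orthonormal basis.

Every invariant metric has the form $\sum_ip_i^{-1}Q|_{\fm_i}$. By (\ref{scal:eq}), the equation $\Ric=g$ becomes
\begin{equation}\label{system:eq}
p_i\frac{\partial s}{\partial p_i}=d_i\quad(1\le i\le\ell),\qquad
s=\frac12\sum_id_ib_ip_i-\frac14\sum_{i,j,k}L_{ijk}\frac{p_ip_j}{p_k}.
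\end{equation}
We refer to the $i$-th equation as $(\mathrm E_i)$. We write $\kappa_{ij}=\frac14L_{ijj}$ for $i\ne j$, and $A_i$ for the total coefficient of the monomial $p_i$ in $s$. By Euler's identity, every solution satisfies $s=\sum_id_i$.

Suppose that (\ref{system:eq}) has infinitely many solutions in $(\C^*)^\ell$. Then the solution set contains an irreducible curve. The $p_i$ are meromorphic functions on its smooth compactification, and they are not all constant. On this curve
\[ \sum_id_i\frac{dp_i}{p_i}=ds=0.\]
So at each point the orders $u_i$ of the $p_i$ satisfy
\begin{equation}\label{order:eq}
\sum_id_iu_i=0 .
\end{equation}
There is a point at which some $u_i$ is non-zero. We call it a \emph{puncture}. All limits below are taken at a puncture. The proof of Theorem~\ref{fin:thm} consists in showing that no puncture exists.

\subsection{Three summands}

\begin{prop}\label{three:prop}
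For $\ell\le3$ there is no puncture.
\end{prop}

\begin{proof}
By adding independent variables we may assume $\ell=3$. Put $\kappa=\frac12L_{123}$. For $\{i,j,k\}=\{1,2,3\}$, equation $(\mathrm E_i)$ reads
\[ d_i=A_ip_i+\frac{Q_i}{p_i}-2p_i^2\Big(\frac{\kappa_{ji}}{p_j}+\frac{\kappa_{ki}}{p_k}\Big)-\kappa p_i\Big(\frac{p_j}{p_k}+\frac{p_k}{p_j}\Big),\]
where $Q_i=\kappa_{ij}p_j^2+\kappa p_jp_k+\kappa_{ik}p_k^2$.

Label the variables so that $u_1\ge u_2\ge u_3$. By (\ref{order:eq}), $u_1>0>u_3$. Then $(\mathrm E_1)$ becomes
\begin{equation}\label{E1:eq}
d_1=\kappa_{13}\frac{p_3^2}{p_1}+\kappa\frac{p_2p_3}{p_1}+\kappa_{12}\frac{p_2^2}{p_1}-\kappa\frac{p_1p_3}{p_2}+o(1).
\end{equation}

\textbf{Case 1: $u_1>u_2>u_3$.} The monomial $p_3^2/p_1$ has a pole and dominates the other three in (\ref{E1:eq}). So $\kappa_{13}=0$. The same argument applied to $p_2p_3/p_1$ gives $\kappa=0$. Hence $\kappa_{12}p_2^2/p_1\to d_1$, which forces $u_2=u_1/2>0$. Now $(\mathrm E_2)$ reads
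\[ d_2=\kappa_{23}\frac{p_3^2}{p_2}-2d_1+o(1).\]
Since $p_3^2/p_2$ has a pole, $\kappa_{23}=0$. Thus $d_2=-2d_1$, which is impossible.

\textbf{Case 2: $u_1=u_2>u_3$.} As before, $\kappa_{13}=0$, and by symmetry $\kappa_{23}=0$. In the sum of $(\mathrm E_1)$ and $(\mathrm E_2)$, the terms with $p_3$ in the numerator cancel, and all other terms tend to zero. Thus $d_1+d_2=0$, which is impossible.

\textbf{Case 3: $u_1>u_2=u_3$.} The ratio $\rho=p_3/p_2$ tends to some $\rho_0\in\C^*$. Put
\[ P=A_2p_2+A_3p_3-\kappa_{23}\frac{p_3^2}{p_2}-\kappa_{32}\frac{p_2^2}{p_3}.\]
All monomials of $s$ other than those of $P-Q_1/p_1$ tend to zero. From (\ref{E1:eq}) and $s=d_1+d_2+d_3$ we get
\[ \frac{Q_1}{p_1}\to d_1,\qquad P\to2d_1+d_2+d_3 .\]

Write $Q_1=p_2^2\,q(\rho)$ and $P=p_2\,r(\rho)$. The functions $q$ and $r$ are not identically zero along the curve. They vanish at $\rho_0$, because $p_2^2/p_1$ and $p_2$ have poles. In particular, $\rho$ is not constant. Let $m_q$ and $m_r$ be the orders of vanishing of $q$ and $r$ at $\rho_0$. Then $m_q\le2$ and $m_r\ge1$.

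Equation $(\mathrm E_3)$ reads
\[ -\frac{Q_1}{p_1}\,\frac{\rho q'}{q}+P\,\frac{\rho r'}{r}=d_3+o(1).\]
Multiplying by $(\rho-\rho_0)/\rho$ and passing to the limit gives
\[ d_1m_q=(2d_1+d_2+d_3)\,m_r>2d_1,\]
which contradicts $m_q\le2$.
\end{proof}

\subsection{Two-step data}

\begin{prop}\label{two:prop}
For two-step data there is no puncture.
\end{prop}

\begin{proof}
Put $x_i=1/p_i$. For $i\in I$ and $j\in J$ the equations are
\begin{equation}\label{two:eq}
\sum_{j\in J}\frac{\kappa_{ij}}{x_j^2}=\frac{d_i}{x_i}-\frac{A_i}{x_i^2},\qquad
2\sum_{i\in I}\kappa_{ij}x_i=A_jx_j-d_jx_j^2 .
\end{equation}
By (\ref{order:eq}), some variable $x$ has a pole at a puncture. The second equation shows that then some $x_i$ with $i\in I$ has a pole.

Let $a>0$ be the largest pole order among the $x_i$ with $i\in I$. In a local coordinate $t$, let $\xi_i$ be the coefficient of $t^{-a}$ in $x_i$, and put $\eta_j=\sum_{i\in I}\kappa_{ij}\xi_i$.

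If $\xi_i\ne0$, the first equation gives
\[ \xi_i\sum_{j\in J}\frac{\kappa_{ij}}{x_j^2}=d_it^a+o(t^a).\]
If $\eta_j\ne0$, the second equation shows that $x_j$ has a pole and that
\[ \frac{\eta_j}{x_j^2}=-\frac{d_j}2t^a+o(t^a).\]
Now compute $\sum_{i,j}\xi_i\kappa_{ij}x_j^{-2}$ by summing first over $j$, and then by summing first over $i$. Comparing the coefficients of $t^a$ gives
\[ \sum_{\xi_i\ne0}d_i=-\frac12\sum_{\eta_j\ne0}d_j .\]
The left-hand side is positive and the right-hand side is not.
\end{proof}

Propositions~\ref{three:prop} and~\ref{two:prop} prove Theorem~\ref{fin:thm}.

\begin{ex}
Let $r\ge3$, and let $n_v\ge5$ for $v\in\Z_r$. Put $G=\prod_v\mathrm{SO}(n_v+n_{v+1})$ and $K=\prod_v\mathrm{SO}(n_v)$, where each factor of $K$ is embedded diagonally in the two adjacent factors of $G$. The isotropy representation has $2r$ pairwise inequivalent summands. The data are two-step: $I$ consists of the summands $\mathfrak{so}(n_v)$, and $J$ of the summands $\R^{n_v}\otimes\R^{n_{v+1}}$.
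\end{ex}

\subsection{Data with a circle of solutions}

\begin{proof}[Proof of Theorem~\ref{formal:thm}]
We use two indices $z,c$ and nine indices $y$, the latter arranged in three triples. Up to order, the non-zero structure constants are
\begin{align*}
L_{zyy}&=16,\\
L_{zyy'}&=4\quad\text{for $y\ne y'$ in the same triple},\\
L_{cyy'}&=8\quad\text{for $y,y'$ in different triples}.
\end{align*}
The remaining data are as follows.
\[
\begin{array}{c|ccc}
i&y&z&c\\\hline
d_i&66&300&900\\
B_i:=\frac12d_ib_i&155&186-\frac1{100}&336+\frac1{50}\\
\sum_{j,k}L_{ijk}&144&216&432
\end{array}
\]
The required inequalities can be read off from this table.

Let $\sigma_a$ and $X_a$ be the sums of $p_y$ and of $1/p_y$ over the $a$-th triple. Put $\sigma=\sum_a\sigma_a$ and $X=\sum_aX_a$. Then
\begin{align*}
s={}&155\,\sigma+B_zp_z+B_cp_c-\frac1{p_z}\Big(3\sum_yp_y^2+\sum_a\sigma_a^2\Big)-2p_z\Big(27+\sum_a\sigma_aX_a\Big)\\
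&-\frac2{p_c}\Big(\sigma^2-\sum_a\sigma_a^2\Big)-4p_c\Big(\sigma X-\sum_a\sigma_aX_a\Big).
\end{align*}

For $\varphi\in\R$ put
\[ p_z=1,\qquad p_c=\frac12,\qquad \sigma_a=6+\frac1{\sqrt{600}}\cos\Big(\varphi+\frac{2\pi a}3\Big),\]
and let the $p_y$ in the $a$-th triple be the roots of
\begin{equation}\label{cubic:eq}
p^3-\sigma_ap^2+11p-6=0 .
\end{equation}
The function $p+11/p-6/p^2$ takes the values $-\frac32$, $\frac{149}{24}$, $\frac{297}{50}$, $\frac{51}8$ at $p=\frac12,\frac43,\frac52,4$. Since $|\sigma_a-6|<\frac1{20}$, the three roots are distinct and positive.

For every $\varphi$ we have
\[ \sigma=18,\qquad X_a=\frac{11}6,\qquad \sum_a\sigma_a^2=108+\frac1{400},\qquad \sum_yp_y^2=42+\frac1{400}.\]
Equation $(\mathrm E_y)$ for $p=p_y$ reads
\[ p\big(155-6p+6\sigma_a-8\sigma-2X\big)+\frac{2\sigma}p=66,\]
which is (\ref{cubic:eq}). Equations $(\mathrm E_z)$ and $(\mathrm E_c)$ read
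\[ B_z+114+\tfrac1{100}=300,\qquad \tfrac12B_c+732-\tfrac1{100}=900,\]
and both hold. As $\varphi$ runs through $\R/2\pi\Z$ we obtain a circle of positive solutions.
\end{proof}

\section{Table}\label{table:sec}
The last column describes the solutions of $\Ric=g$.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
space or data & hypothesis & solutions\\\hline
$V_k(\R^n)$ & $n$ large & moduli of dimension $\ge\lfloor k/96\rfloor$\\
$V_k(\C^n)$, $V_k(\HH^n)$ & $n$ large & moduli of dimension $\ge\lfloor k/48\rfloor$\\
inequivalent summands & $\ell=3$ & at most $13$\\
inequivalent summands & two-step & finitely many\\
data of Theorem~\ref{formal:thm} & $\ell=11$ & include a circle\\\hline
\end{tabular}
\end{center}

\end{document}
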